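# Stable solutions of higher-order semilinear equations are regular up to the optimal dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real $s>1$ we prove a universal interior Hölder estimate for stable solutions of $(-\Delta)^s u=f(u)$, where $f$ is any nonnegative nondecreasing nonlinearity. The range of dimensions is optimal; for the bilaplacian it is $n\le12$. For the biharmonic Navier problem we prove the estimate up to the boundary. Hence the extremal solution is smooth for $n\le 12$, for all convex superlinear nonlinearities and all smooth bounded domains. This was known for $n\le5$. We also prove the Liouville theorem for finite Morse index solutions of the Lane–Emden equation up to the Joseph–Lundgren exponent, for every $s>1$.

## 1. Introduction

Let $A=(-\Delta)^s$ on $\mathbb R^n$, and put
$$[\phi]_\sigma=\big\||\xi|^\sigma\hat\phi\big\|_{L^2},\qquad \|u\|_{L^1_s}=\int_{\mathbb R^n}\frac{|u|\,dx}{(1+|x|)^{n+2s}} .$$
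Let $f\in C^1(\mathbb R)$. A *solution* of $Au=f(u)$ in an open set $\Omega$ is a function $u\in L^1_s\cap L^\infty_{\rm loc}(\Omega)$ that satisfies the equation in $\mathcal D'(\Omega)$. It is *stable* if
$$\int f'(u)\phi^2\le[\phi]_s^2\qquad\text{for all }\phi\in C_c^\infty(\Omega).$$

For $n>2s$ set
$$a=\frac{n-2s}2,\qquad \gamma(\lambda)=2^s\,\frac{\Gamma(s+\lambda/2)}{\Gamma(\lambda/2)},\qquad \Lambda=\gamma(2)\gamma(2a),\qquad H=\gamma(a)^2 .$$
Then $H$ is the sharp constant in Hardy's inequality $H\int|x|^{-2s}\phi^2\le[\phi]_s^2$ [He]. The function $-2s\log|x|$ is an unbounded weak solution of $Au=\Lambda e^u$, and it is stable exactly when $\Lambda\le H$. So the natural range for regularity is
$$n\le 2s,\qquad\text{or}\qquad n>2s\ \text{ and }\ \Lambda>H. \tag{G}$$
For $s=1,2,3,4$, condition (G) reads $n\le 9,\,12,\,14,\,17$ respectively.

### Previous results

For $s=1$, Cabré, Figalli, Ros-Oton and Serra [CFRS] proved a universal Hölder estimate for $n\le9$ and $f\geq0$, solving a problem of Brezis. For $0<s<1$, condition (G) was identified by Ros-Oton [R] for the exponential nonlinearity. After partial results such as [CS], Xiao [X] recently proved the interior estimate under (G) for nonnegative convex $f$. These proofs use truncation or positivity properties that fail for $s>1$.

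For $s>1$, the most studied case is the Navier problem
$$\Delta^2u=\lambda f(u)\ \text{ in }\Omega,\qquad u=\Delta u=0\ \text{ on }\partial\Omega, \tag{1.1}$$
where
$$f\in C^\infty([0,\infty))\text{ is increasing and convex},\qquad f(0)>0,\qquad f(t)/t\to\infty. \tag{1.2}$$
There is $\lambda^*\in(0,\infty)$ such that (1.1) has a minimal classical solution $u_\lambda$ for $0<\lambda<\lambda^*$. It is stable, and it increases to the *extremal solution* $u^*$ as $\lambda\uparrow\lambda^*$ [BG]. Boundedness of $u^*$ was known in the following cases.

- For general $f$, when $n\le5$; and when $n\le 7$ if $\liminf ff''/f'^2>0$ (Cowan, Esposito and Ghoussoub [CEG]).
- For $n\le12$, when $f=e^u$ [DGGW], when $f=(1+u)^p$ [HHY], and when $ff''/f'^2$ has a limit at infinity [A].

For $f=e^u$ in a ball, $u^*$ is unbounded when $n\ge13$ (see [DGGW, A]). Radial stable solutions with general $f$ were treated for $n\le9$ by Warnault [W]. To my knowledge, the optimal dimension for general $f$ had not been reached for any $s>1$.

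Finite Morse index solutions of $Au=|u|^{p-1}u$ were classified by Farina [F] for $s=1$. The later work covers $0<s<1$ [DDW], $1<s<2$ [FW] and $s=2$ [DDWW]. Luo, Wei and Zou [LWZ] treated $2<s\le3$, $s=4$, and integer $s$ in large dimensions. These later proofs rest on monotonicity formulas. For noninteger $s>1$ they use the higher-order extension problem, whose functional framework was developed by Cora and Musina [CM].

### New results

**Theorem 1.** *Let $s>1$ be real and $n\geq1$.*

*(a) Assume (G). There are $\alpha\in(0,1)$ and $C$, depending only on $n$ and $s$, with the following property. If $f\ge0$, $f'\ge0$, and $u$ is a stable solution of $Au=f(u)$ in $B_1$, then*
$$\|u\|_{C^\alpha(B_{1/2})}+\|u\|_{H^s(B_{1/2})}\le C\|u\|_{L^1_s}.$$

*(b) If (G) fails, there are smooth stable solutions $u_k$, with positive increasing nonlinearities $f_k$, such that $\|u_k\|_{L^1_s}$ is bounded and $u_k(0)\to\infty$.*

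For integer $s$ one may extend $u$ by zero outside $B_1$, so the right side in (a) becomes $C\|u\|_{L^1(B_1)}$.

**Theorem 2.** *Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain, $2\le n\le12$, and let $f\ge0$, $f'\ge0$. Let $u\in C^4(\overline\Omega)$ solve (1.1) with $\lambda=1$, and assume $\int f'(u)\phi^2\le\int(\Delta\phi)^2$ for all $\phi\in H^2\cap H^1_0(\Omega)$. Then, for some $\alpha=\alpha(n)>0$,*
$$\|u\|_{C^\alpha(\overline\Omega)}+\|u\|_{H^2(\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}.$$
*In particular, the extremal solution of (1.1) is smooth for every $f$ satisfying (1.2).*

**Theorem 3.** *Let $s>1$, $n>2s$, $p>1$, $\beta=\frac{2s}{p-1}$ and $p_S=\frac{n+2s}{n-2s}$. Let $u$ solve $Au=|u|^{p-1}u$ in $\mathbb R^n$. Assume that $u$ has finite Morse index or is stable outside a compact set. If $p<p_S$, or if $p>p_S$ and*
$$p\,\gamma(\beta)\gamma(2a-\beta)>H, \tag{1.3}$$
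*then $u\equiv0$. If $p=p_S$, then $u\in\dot H^s\cap L^{p+1}$.*

Inequality (1.3) is the Joseph–Lundgren condition. It says that the singular solution $c|x|^{-\beta}$ is unstable.

### The idea

Let $V=f'(u)$. Monotonicity of $f$ and stability say that $0\le V\le A$. Ignoring localization, multiplication by $V$ is therefore a contraction from $\dot H^s$ to $\dot H^{-s}$. For every vector field $Y$ we have $V\,Yu=YAu$, so
$$[YAu]_{-s}\le[Yu]_s .$$
This inequality does not involve $f$.

We take $Y=|x|^{-a-\alpha}x\cdot\nabla$, the analogue of the field used in [CC, CFRS]. The Mellin transform diagonalizes both sides, and their leading terms cancel. We show that under (G) the difference of the squares is coercive, uniformly over all spherical harmonics. Cylinder symbols also appear in [X], with a different use of stability. No extension problem or monotonicity formula is needed.

## 2. Preliminaries

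Assume $s>1$ and $n>2s$. Write $r=|x|$ and $X=x\cdot\nabla$. Let $I=c_{n,s}r^{-2a}>0$ be the fundamental solution of $A$.

### A local representation

Fix a radial $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ near $0$. Put
$$I_\rho=\zeta(\cdot/\rho)I,\qquad \kappa_\rho=\delta_0-AI_\rho=A(I-I_\rho).$$
Then $\kappa_\rho=\rho^{-n}\kappa_1(\cdot/\rho)$, and $\kappa_1$ is smooth with all derivatives $O((1+r)^{-n-2s})$. Suppose $u\in L^1_s$ and $Au=F\in L^\infty_{\rm loc}$ in $\Omega$. Testing the equation with $I_\rho*\phi$ gives
$$u=I_\rho*F+\kappa_\rho*u\qquad\text{where }\operatorname{dist}(\cdot,\Omega^c)>\rho. \tag{2.1}$$
Hence solutions are locally $C^\theta$ for all $\theta<2s$. It follows that $f(u)\in C^1$, and then that $u$ is locally $C^\theta$ for all $\theta<2s+1$.

### The cylinder

Use $t=\log r$ to identify $\mathbb R^n\setminus\{0\}$ with $\mathcal C=\mathbb R\times S^{n-1}$. Let $\|\cdot\|$ be the norm of $L^2(\mathcal C)$, and write $\partial=\partial_t=X$. A *multiplier* is a function of the degree $\ell\in\{0,1,2,\dots\}$ of spherical harmonics and of the frequency $\xi$ dual to $t$.

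For a spherical harmonic $\mathsf Y_\ell$, the classical formula for Fourier transforms of homogeneous functions gives, away from the origin,
$$A(r^{z-a}\mathsf Y_\ell)=\Theta_\ell(z)\,r^{z-a-2s}\mathsf Y_\ell,\qquad \Theta_\ell(z)=\gamma(\ell+a+z)\gamma(\ell+a-z).$$
By analytic continuation this holds for $|\operatorname{Re}z|<a+2s$. For real $|b|<a+2s$, the map $w\mapsto r^{b-a}w$ is bounded from $L^2(\mathcal C)$ to $L^1_s$. Fourier inversion and density therefore give
$$A(r^{b-a}w)=r^{b-a-2s}\,\Theta(b+\partial)w\quad\text{in }\mathcal D'(\mathbb R^n\setminus\{0\}),\qquad w\in L^2(\mathcal C). \tag{2.2}$$

Define the multipliers
$$K=\Theta_\ell(i\xi)^{1/2},\qquad Z_b=\frac{\Theta_\ell(b+i\xi)}{\Theta_\ell(i\xi)},\qquad \varrho=1+\ell+|\xi| .$$
Since $C_c^\infty(\mathbb R^n\setminus\{0\})$ is dense in $\dot H^s$, formula (2.2) and duality yield
$$[\phi]_s=\|K(r^a\phi)\|,\qquad [g]_{-s}=\|K^{-1}(r^{a+2s}g)\|. \tag{2.3}$$

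By Stirling's formula, $K\asymp\varrho^s$ and $|\partial_\xi^jK|\le C_j\varrho^{s-j}$. For large $\varrho$ it also gives $(\log\Theta_\ell)^{(j)}(b+i\xi)=O(\varrho^{-j})$ when $j\ge1$ and $0\le b\le a+1$. Moreover $(\log\Theta_\ell)'(i\xi)$ is purely imaginary. Consequently, for all $\ell,\xi$ and $0\le b\le a+1$,
$$|Z_b-1|\le C\varrho^{-1},\qquad |\partial_\xi Z_b|+\big|\partial_b|Z_b|^2\big|\le C\varrho^{-2}. \tag{2.4}$$

Finally, put
$$\mathcal F[h](\xi)=2\int_0^\infty h(t)\cos\xi t\,dt,\qquad k_s(t)=\frac{1-e^{-2st}}{1-e^{-2t}}.$$
We will often use the identity $\mathcal F[(e^{-xt}-e^{-x't})/t]=\log\frac{x'^2+\xi^2}{x^2+\xi^2}$. Gauss's integral for the digamma function gives $(\log\gamma)'(\lambda)=\int_0^\infty e^{-\lambda t}k_s(t)\,dt$. Hence, for $0\le b\le a$,
$$-\log|Z_b|^2=\mathcal F\Big[e^{-(\ell+a-b)t}(1-e^{-bt})^2\,\frac{k_s(t)}t\Big]. \tag{2.5}$$
When $\ell=0$ and $b=a$, the integral is improper and we require $\xi\ne0$.

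## 3. The multiplier inequality

In this section $a>0$ and $s$ are independent real parameters. Our goal is the following.

**Proposition 4.** *If $s>1$ and $\Lambda>H$, there are $\alpha\in(0,1)$ and $\delta>0$ such that, for all $\ell$ and $\xi$,*
$$q_\alpha:=|i\xi+\alpha-2s|^2\,|Z_{a+\alpha}|^2-|i\xi+\alpha|^2\ \ge\ \delta .$$

We first study $\alpha=0$. By (2.5),
$$\Phi_{s,\ell}(\xi):=\log\frac{(4s^2+\xi^2)|Z_a|^2}{\xi^2}=\mathcal F[k_s\Psi_\ell],\qquad \Psi_\ell(t)=\frac{1-e^{-2t}-e^{-\ell t}(1-e^{-at})^2}{t}.$$
The function $\Psi_0$ decays exponentially, so $\Phi_{s,0}$ extends continuously to $\xi=0$. The identity $\lambda\gamma(\lambda+2)=(\lambda+2s)\gamma(\lambda)$ gives $\Phi_{s,0}(0)=2\log(\Lambda/H)$.

**Lemma 5.** *If $s>1$, then $(\log k_s)'<0$, $(\log k_s)''>0$ and $(\log k_s)'''<0$ on $(0,\infty)$.*

*Proof.* We have $(\log k_s)'''=2t^{-3}(j(st)-j(t))$, where $j(t)=t^3\cosh t/\sinh^3t$. The inequality $j'<0$ is equivalent to $3\sinh x<x(2+\cosh x)$ for $x=2t$, which follows by comparing Taylor coefficients. This gives the third sign. The other two follow because the derivatives of $\log k_s$ vanish at infinity. ∎

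**Lemma 6.** *Let $s>1$, and assume that $a\le4$ or $\Lambda>H$. Then $\Phi_{s,\ell}(\xi)\ge c/(1+\xi^2)$, with $c>0$ independent of $\ell$ and $\xi$. In particular, $a\le4$ implies $\Lambda>H$.*

*Proof.* In Steps 1–4 we find $\sigma\in[1,s)$ such that $\Phi_{\sigma,\ell}\ge0$ for all $\ell$. Step 5 passes from $\sigma$ to $s$. Write $y=\xi^2$.

**Step 1: order one.** For $c\ge a$ put
$$P=c^2+y,\qquad D=((c-a)^2+y)((c+a)^2+y),\qquad \mathcal L(c,y)=\log\frac{P^2}{D}.$$
Then $\mathcal L(c,\xi^2)=\mathcal F[e^{-(c-a)t}(1-e^{-at})^2/t]$, and
$$e^{-\mathcal L}=1-\frac{2a^2}P+\frac{a^2(a^2+4y)}{P^2}.$$
Minimizing over $P$ gives
$$\mathcal L(c,y)\le\log\Big(1+\frac{a^2}{4y}\Big). \tag{3.1}$$
Equality holds when $c^2=a^2+3y$, and $\mathcal L$ decreases in $c$ for $c^2\ge a^2+3y$. Therefore
$$\Phi_{1,\ell}=\log\Big(1+\frac4y\Big)-\mathcal L(\ell+a,y)\ge\log\frac{4+y}{a^2/4+y}. \tag{3.2}$$
If $a\le4$, we take $\sigma=1$.

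In Steps 2–4 assume $a>4$. Then $\Phi_{1,0}(0)=2\log(4/a)<0<\Phi_{s,0}(0)$. Let $\sigma\in(1,s)$ be the smallest number with $\Phi_{\sigma,0}(0)=0$.

**Step 2: the mode $\ell=0$.** We have
$$\Psi_0(t)=\int_2^{2a}\operatorname{sgn}(x-a)\,e^{-xt}dx .$$
Hence $-\Psi_0'>a\Psi_0$ and $\Psi_0''\ge a^2\Psi_0$. The function $e^{at}\Psi_0$ decreases from $2$ to $-\infty$. So $\Psi_0$ changes sign exactly once, from positive to negative, at some $t_0$.

Let $k=k_\sigma$ and $\psi=k\Psi_0$. Since $k'<0$,
$$\psi''\ge(a^2k-2ak'+k'')\Psi_0=m\psi,\qquad m=(a-(\log k)')^2+(\log k)''.$$
By Lemma 5, $m$ is positive and decreasing. Thus $m\psi\ge m_0\psi$, where $m_0=m(t_0)$. Integrating by parts twice and using $\mathcal F[\psi](0)=0$, we obtain
$$(\xi^2+m_0)\,\Phi_{\sigma,0}(\xi)=2\int_0^\infty(\psi''-m_0\psi)(1-\cos\xi t)\,dt\ge0 .$$

**Step 3: the modes $\ell\ge1$.** For $\tau\in[2,2\sigma]$ define
$$T(\tau)=\tau\exp\big(-\tfrac12\Phi_{\tau/2,0}(0)\big),\qquad J(x,\xi)=\mathcal F\Big[e^{-xt}\,\frac{(1-e^{-at})^2}{1-e^{-2t}}\Big](\xi).$$
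By the choice of $\sigma$, we have $T\ge\tau$, $T(2)=a/2$ and $T(2\sigma)=2\sigma$. Differentiating in $\tau$ gives
$$\partial_\tau\Phi_{\tau/2,\ell}=\frac{2\tau}{\tau^2+y}-J(\tau+\ell,\xi),\qquad \frac{2T'}T=J(\tau,0)>0. \tag{3.3}$$
In Step 4 we prove
$$(T^2+1+y)\,\mathcal L(c',y)\le4TT'\qquad\text{for all }c'\ge\tau+a,\ y\ge0. \tag{3.4}$$
Since $\log\frac{1+x}{1-x}\ge2x$ for $0\le x<1$, this implies
$$\mathcal L(c',\xi^2)\le T'\log\frac{(T+1)^2+\xi^2}{(T-1)^2+\xi^2}.$$

Take $c'=\tau+\ell-1+a$. Convolve both sides in $\xi$ with the probability density $\frac\pi4\operatorname{sech}^2(\pi\xi/2)$. Inside $\mathcal F$, this is multiplication by $t/\sinh t$. The left side becomes $2J(\tau+\ell,\xi)$, and the right side becomes $2T'\mathcal F[e^{-Tt}]$. Hence
$$J(\tau+\ell,\xi)\le\frac{2TT'}{T^2+y}.$$
By (3.3), the quantity $\Phi_{\tau/2,\ell}-\log\frac{\tau^2+y}{T^2+y}$ is therefore nondecreasing in $\tau$. By (3.2) it is nonnegative at $\tau=2$. At $\tau=2\sigma$ we get $\Phi_{\sigma,\ell}\ge0$.

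**Step 4: proof of (3.4).** Put
$$c=\tau+a,\qquad \Pi=c^2-a^2=\tau(\tau+2a),\qquad \mathcal L_0=\mathcal L(c,0),\qquad M=\frac{25\tau^2+(\tau+2a)^2}{30}\ge\frac\Pi3 .$$

*(i) Bounds in terms of $T$.* The number $J(\tau,0)$ increases with $a$. Evaluating it at $a=4$ gives
$$\frac{T'}T\ge\frac1\tau+\frac1{\tau+2}-\frac1{\tau+4}-\frac1{\tau+6}.$$
Integrating from $\tau=2$,
$$T\ge\frac{3a\tau(\tau+2)}{(\tau+4)(\tau+6)}\ge\frac{3a\tau}{\tau+10}.$$
In particular $a\le2T$ and $\Pi\le5T^2$. Moreover
$$30M\le25\tau^2+\Big(\tau+\frac{2T}3+\frac{20T}{3\tau}\Big)^2.$$
For fixed $T$, the right side is convex in $\tau\in[2,T]$. Its endpoint values are $104+16T+16T^2$ and $25T^2+\frac{25}9(T+4)^2$. Both are at most $30T^2+40T$ when $T\ge2$. Hence
$$M\le T^2+\tfrac43T. \tag{3.5}$$

*(ii) Reduction to $c'=c$ and $y\le\Pi/3$.* For $y\le\Pi/3$, Step 1 gives $\mathcal L(c',y)\le\mathcal L(c,y)$. For $y\ge\Pi/3$, inequality (3.1) bounds the left side of (3.4) by
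$$\int_0^{a^2/4}\frac{T^2+1+y}{x+y}\,dx .$$
This integral decreases in $y$, because $T^2\ge a^2/4$. At $y=\Pi/3$ it equals $(T^2+1+y)\mathcal L(c,y)$. So it suffices to treat $c'=c$ and $0\le y\le\Pi/3$.

*(iii) The left side.* In this range $\mathcal L=\mathcal L(c,y)>0$, and
$$\mathcal L\le2\sinh\frac{\mathcal L}2=\frac{a^2(2c^2-a^2-2y)}{P\sqrt D},\qquad -\partial_y\mathcal L=\frac{2a^2(3c^2-a^2-y)}{PD}.$$
Thus $\mathcal L\le\frac13\sqrt D\,(-\partial_y\mathcal L)$. The AM–GM inequality gives
$$\sqrt D\le\tfrac52(\tau^2+y)+\tfrac1{10}\big((\tau+2a)^2+y\big)\le3(M+y).$$
Hence $(M+y)\mathcal L$ is nonincreasing in $y$. Using $y\le M$ and (3.5),
$$(T^2+1+y)\mathcal L\le\frac{M(T^2+1+y)}{M+y}\,\mathcal L_0\le\max\Big\{T^2+1,\frac{T^2+1+M}2\Big\}\mathcal L_0\le\Big(T^2+\frac23T+\frac12\Big)\mathcal L_0 .$$

*(iv) The right side.* Let $\omega(t)=e^{-\tau t}(1-e^{-at})^2/t$. Then
$$\int_0^\infty\omega=\frac{\mathcal L_0}2=\log\frac{c^2}\Pi\le\frac{a^2}{c\sqrt\Pi},\qquad \int_0^\infty t\,\omega=\frac{2a^2}{c\,\Pi}.$$
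So the mean of $t$ with respect to $\omega$ is at least $2/\sqrt\Pi\ge2/(\sqrt5\,T)$. Also
$$J(\tau,0)=\int_0^\infty(t+t\coth t)\,\omega(t)\,dt.$$
The function $t+t\coth t$ is convex and increasing, and it is at least $1+t+t^2/4$ on $[0,1]$. Jensen's inequality gives
$$4TT'=2T^2J(\tau,0)\ge\Big(T^2+\frac2{\sqrt5}T+\frac15\Big)\mathcal L_0 .$$
Since $(\frac2{\sqrt5}-\frac23)T>\frac3{10}$ for $T\ge2$, inequality (3.4) follows.

**Step 5: raising the order.** We have $k_s=(1+h)k_\sigma$, where $h(t)=k_{s/\sigma}(\sigma t)-1$. The function $h$ is smooth on $[0,\infty)$ and decays exponentially. By Lemma 5, $h''>0$. Therefore
$$\mathcal F[h](\xi)=\frac2{\xi^2}\int_0^\infty h''(t)(1-\cos\xi t)\,dt\ge\frac c{1+\xi^2},$$
where we used continuity and the Riemann–Lebesgue lemma. Since $\Phi_{\sigma,\ell}\ge0$,
$$\Phi_{s,\ell}=\Phi_{\sigma,\ell}+\frac1{2\pi}\mathcal F[h]*\Phi_{\sigma,\ell}\ge\frac{c'}{1+\xi^2}\int_{\mathbb R}\frac{\Phi_{\sigma,\ell}(\nu)}{1+\nu^2}\,d\nu .$$
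By Plancherel's theorem, the last integral equals $2\pi\int_0^\infty k_\sigma\Psi_\ell\, e^{-t}dt$, which increases with $\ell$. It is positive for $\ell=0$, because $\Phi_{\sigma,0}$ is nonnegative and not identically zero. ∎

*Proof of Proposition 4.* By Lemma 6,
$$q_0=\xi^2(e^{\Phi_{s,\ell}}-1)\ge \frac{c\,\xi^2}{1+\xi^2}.$$
For $\ell\ge1$, formula (2.5) gives $|Z_a|\ge c_1>0$, so also $q_0\ge4s^2c_1^2-\xi^2$. Thus $q_0$ has a positive lower bound outside the set $\{\ell=0,\ |\xi|\le1\}$. By (2.4), $|q_\alpha-q_0|\le C\alpha$ uniformly. So $q_\alpha$ has a positive lower bound there for small $\alpha$.

For $\ell=0$ and $z=\alpha+i\xi$,
$$q_\alpha=|z|^2\left(\frac{|\gamma(2-z)\gamma(2a+z)|^2}{|\gamma(a+i\xi)|^4}-1\right).$$
At $\alpha=0$ the bracket equals $e^{\Phi_{s,0}(\xi)}-1>0$. By continuity it has a positive lower bound for $|\xi|\le1$ and small $\alpha$. Since $|z|\ge\alpha$, any sufficiently small $\alpha>0$ works. ∎

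## 4. Proof of Theorem 1(a)

If $n\le2s$, regard $u$ as a function of $\lfloor2s\rfloor+1$ variables. This preserves the equation and, up to constants, the $L^1_s$ norm. It preserves stability, since $(|\xi|^2+|\xi'|^2)^s\ge|\xi|^{2s}$. In the new dimension $0<a\le\frac12$, so $\Lambda>H$ by Lemma 6. We may therefore assume $n>2s$ and $\Lambda>H$.

Fix $\alpha,\delta$ from Proposition 4 and put $b=a+\alpha$. Define a multiplier $B$ by
$$i\xi+B=(i\xi+\alpha-2s)Z_b .$$
By (2.4), $|B|\le C$ and $|\partial_\xi B|\le C\varrho^{-1}$. Proposition 4 says that
$$\|(\partial+B)v\|^2-\|(\partial+\alpha)v\|^2\ge\delta\|v\|^2\qquad\text{whenever }v,\partial v\in L^2(\mathcal C). \tag{4.1}$$

### Localization

We must insert a cutoff without losing the cancellation in (4.1). Fix a smooth $\eta_0:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. For small $\varepsilon>0$ put
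$$\eta(t)=\eta_0(\varepsilon t),\qquad R=K\eta K^{-1}-\eta .$$
Constants written $C$ do not depend on $\varepsilon$.

**Lemma 7.** *We have $\|R\|_{L^2\to L^2}\le C\varepsilon$. If $v,\partial v\in L^2(\mathcal C)$, then*
$$\|K^{-1}\eta K(\partial+B)v\|^2-\|K\eta K^{-1}(\partial+\alpha)v\|^2\ge\delta\|\eta v\|^2-C\varepsilon\|v\|^2 .$$

*Proof.* Write $\eta'(t)=\int m(\mu)e^{i\mu t}d\mu$. Then $\int|m|(1+|\mu|)^k d\mu\le C_k\varepsilon$ for every $k$. For a multiplier $G$,
$$[G,\eta]=\int m(\mu)\,e^{i\mu t}\,\frac{G(\ell,\xi+\mu)-G(\ell,\xi)}{i\mu}\,d\mu, \tag{4.2}$$
where the multiplier acts first. A shift of $\xi$ by $\mu$ changes $\varrho$ by a factor of at most $1+|\mu|$.

Write $S=O_j(\varepsilon)$ if $\varrho^{j_1}S\varrho^{j_2}$ has norm $O(\varepsilon)$ whenever $j_1,j_2\ge0$ and $j_1+j_2\le j$. Formula (4.2) gives $[B,\eta]=O_1(\varepsilon)$. It also gives $R=\int m(\mu)e^{i\mu t}G_\mu\,d\mu$, where
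$$G_\mu=\frac{K(\xi+\mu)-K(\xi)}{i\mu K(\xi)},\qquad |\partial_\xi^jG_\mu|\le C(1+|\mu|)^{C}\varrho^{-1-j}\quad(j=0,1).$$
So $R=O_1(\varepsilon)$. Applying (4.2) to $G_\mu$ shows that $[R,\eta]=O_2(\varepsilon)$. The same bounds hold for $R^*=K^{-1}\eta K-\eta$.

The two vectors in the statement equal $(\partial+B)\eta v+S_1v$ and $(\partial+\alpha)\eta v+S_2v$, where
$$S_1=R^*(\partial+B)-\eta'+[\eta,B],\qquad S_2=R(\partial+\alpha)-\eta' .$$
Both operators are $O_0(\varepsilon)$, and $S_1-S_2=(R^*-R)\partial+O_1(\varepsilon)$. The difference of the squared norms is therefore
$$\|(\partial+B)\eta v\|^2-\|(\partial+\alpha)\eta v\|^2+2\operatorname{Re}\langle\eta\,\partial v,(R^*-R)\partial v\rangle+O(\varepsilon)\|v\|^2 .$$
Since $R^*-R$ is skew-adjoint, the third term equals $\langle\partial v,[\eta,R^*-R]\partial v\rangle$. This is $O(\varepsilon)\|v\|^2$, because the commutator is $O_2(\varepsilon)$. Now apply (4.1) to $\eta v$. ∎

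### The estimate

Let $F=f(u)\ge0$ and $V=f'(u)\ge0$. Assume first that
$$N:=\|u\|_{L^\infty(B_1)}+\|u\|_{L^1_s}<\infty .$$
Fix $\chi\in C_c^\infty(B_{1/2})$ with $\chi=1$ on $B_{1/4}$, and put $U=\chi\,(u-u(0))$.

**Step 1: energy.** Let $F_1=F\,1_{B_{3/4}}$. Testing the equation with a cutoff gives $\int F_1\le CN$. By (2.1),
$$I*F_1\le I_{1/8}*F+CN\le CN\quad\text{on }B_{3/4}.$$
Hence $[I*F_1]_s^2=\int F_1\,(I*F_1)\le CN^2$. On $B_{5/8}$ we have
$$u-I*F_1=\kappa_{1/8}*u-(I-I_{1/8})*F_1,$$
and every derivative of this function is $O(N)$. Therefore
$$\|u\|_{H^s(B_{1/2})}+\|U\|_{H^s}\le CN. \tag{4.3}$$

**Step 2: stability.** Put $w=r^{-\alpha}U$ and $v=Kw$. By (2.3),
$$\|v\|=[r^{-b}U]_s,\qquad \|(\partial+\alpha)v\|=[r^{-b}XU]_s.$$
Both are finite. Indeed, $r^{-b}x_i\in H^s_{\rm loc}$ because $\alpha<1$. Both $U$ and $XU$ have the form $\sum x_iU_i$, with compactly supported $U_i\in C^\theta$ for some $\theta>s$, and such $U_i$ are multipliers of $H^s$.

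Take $\varepsilon$ so small that $\eta$ vanishes for $r\geq1/10$. Define
$$\phi=\eta r^{-b}Xu,\qquad g=V\phi=\eta r^{-b}XF,\qquad h=I*g .$$
The functions $\phi$ and $\chi h$ lie in $H^s$ and have compact support in $B_1$. Since $V\ge0$, stability gives
$$2[g]_{-s}^2=2\int V\phi\,\chi h\le\int V\phi^2+\int V(\chi h)^2\le[\phi]_s^2+[\chi h]_s^2 .$$
The function $h_1=(1-\chi)h$ is orthogonal to $h$ in $\dot H^s$, because $\int gh_1=0$. So $[\chi h]_s^2=[g]_{-s}^2+[h_1]_s^2$, and we obtain
$$[g]_{-s}^2\le[\phi]_s^2+[h_1]_s^2 . \tag{4.4}$$

**Step 3: the terms of (4.4).** By (2.3), $[\phi]_s=\|K\eta K^{-1}(\partial+\alpha)v\|$.

In $B_{1/4}$ we have $AU=F+e$, where $e=-A\big((1-\chi)(u-u(0))\big)$ satisfies $|\nabla e|\le CN$ on $B_{1/8}$. By (2.2),
$$r^{a+2s}g=G_1-G_2,\qquad G_1=\eta K(\partial+B)v,\qquad G_2=\eta r^{2s-\alpha}Xe .$$
Here $\|G_2\|\le CN$ and $\|G_1\|_{H^{-s-1}(\mathcal C)}\le C\|v\|$. Since $2s\ge s+1$, we have $\|K^{-2}G_1\|\le C\|v\|$. Hence
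$$[g]_{-s}^2\ge\|K^{-1}\eta K(\partial+B)v\|^2-CN\|v\| .$$

For $|x|\ge1/4$, the derivative $D^jh(x)$ is the pairing on $\mathcal C$ of $G_1-G_2$ with $y\mapsto|y|^aD^jI(x-y)$. On the support of $\eta$, where $|y|\le e^{-1/\varepsilon}$, this function and its cylinder derivatives are $O(|y|^a|x|^{-2a-j})$. Thus
$$|D^jh(x)|\le C_j\,e^{-a/\varepsilon}(\|v\|+N)\,|x|^{-2a-j}.$$
By (2.3), it follows that $[h_1]_s\le C(\varepsilon\|v\|+N)$.

Combining these bounds with (4.4) and Lemma 7, we get
$$\delta\|\eta v\|^2\le C\big(\varepsilon\|v\|^2+N\|v\|+N^2\big).$$
On the other hand, $(1-\eta)v=K(1-\eta)w+Rv$. So (2.3) and (4.3) give
$$\|(1-\eta)v\|\le C_\varepsilon N+C\varepsilon\|v\|.$$
Fixing $\varepsilon=\varepsilon(n,s)$ small, we conclude that $\|v\|\le CN$. In particular,
$$\int_{B_{1/4}}\frac{|u-u(0)|^2}{|x|^{n+2\alpha}}\,dx\le\|w\|^2\le CN^2 .$$
The hypotheses are invariant under translation and scaling. Campanato's criterion therefore gives
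$$\|u\|_{C^\alpha(B_{1/2})}\le CN. \tag{4.5}$$

**Step 4: removing the supremum norm.** We no longer assume $N<\infty$. Let $d(x)=\frac78-|x|$ and $S=\sup_{B_{7/8}}d^n|u|<\infty$. Given $x_0\in B_{7/8}$, put $\rho=d(x_0)/2$. For the function $u(x_0+\rho\,\cdot)$, the quantity $N$ is at most $C\rho^{-n}(S+\|u\|_{L^1_s})$.

Apply (4.5) to this function and compare $u(x_0)$ with its mean on $B_{\theta\rho}(x_0)$, where $0<\theta<\frac12$. We find
$$\rho^n|u(x_0)|\le C\theta^\alpha S+C\theta^{-n}\|u\|_{L^1_s}.$$
Taking the supremum over $x_0$ and choosing $\theta$ small gives $S\le C\|u\|_{L^1_s}$. Theorem 1(a) now follows from (4.3), (4.5) and a covering argument. ∎

## 5. Proof of Theorem 1(b)

Assume $n>2s$ and $\Lambda\le H$. By Lemma 6, $a>4$. We use the formula [DKK]
$$A(1+r^2)^{-\beta}=4^s\frac{\Gamma(\beta+s)\Gamma(\frac n2+s)}{\Gamma(\beta)\Gamma(\frac n2)}\;{}_2F_1\big(\beta+s,\tfrac n2+s;\tfrac n2;-r^2\big),\qquad\beta>0 .$$
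Divide by $\beta$ and let $\beta\downarrow0$, using $A1=0$. This computes $F=Au$ for $u=-\log(1+r^2)$, and shows that $F\to0$ at infinity.

Let $V=F'(r)/u'(r)$ and $z=r^2/(1+r^2)$. Differentiation and Pfaff's transformation give
$$r^{2s}V=c\,z^sy(z),\qquad y={}_2F_1\big(s+1,-s;\tfrac n2+1;z\big),\qquad c=4^s\frac{\Gamma(s+1)\Gamma(\frac n2+s+1)}{\Gamma(\frac n2+1)} .$$
Gauss's summation formula gives $c\,y(1)=\Lambda$. Euler's transformation gives
$$y=(1-z)^{n/2}\,{}_2F_1\big(a,\tfrac n2+1+s;\tfrac n2+1;z\big)>0 .$$

Let $q=zy'/y$, so that $q(0)=0$. By the hypergeometric equation,
$$z(1-z)q'=(1-z)(q-q^2)-(\tfrac n2+1-2z)q-s(s+1)z .$$
When $q=-s$, the right side equals $s(a-2z)>0$. Hence $q>-s$ on $[0,1)$, which means that $z^sy$ is increasing. Therefore
$$0<V\le\Lambda r^{-2s}\le Hr^{-2s}.$$

It follows that $F=f(u)$ for a smooth, positive, increasing $f$ with $f'(u)=V$. By Hardy's inequality, $u$ is stable in $\mathbb R^n$. The functions
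$$u_k(x)=u(kx)+2\log k=-\log(k^{-2}+|x|^2)$$
have the required properties. ∎

## 6. Proof of Theorem 2

Now $s=2$. Put $F=f(u)$, $V=f'(u)$, $u_1=-\Delta u$ and $d=\operatorname{dist}(\cdot,\partial\Omega)$. By the maximum principle, $u_1\ge0$ and $u\ge0$.

### Step 1: the global energy

Let $E=\int u_1^2=\int uF$, so that $\|u\|_{H^2}^2\le CE$. We show that $E\le C\|u\|_{L^1}^2$.

Let $Y$ be a smooth vector field equal to the outer normal $\nu$ on $\partial\Omega$. Since $0\le\int_0^uf\le uF$, an integration by parts gives $|\int F\,Yu|\le CE$. Green's formula gives the Pohozaev identity
$$\int_\Omega F\,Yu=-\frac12\int_\Omega(\operatorname{div}Y)u_1^2+\int_\Omega u_1\,[-\Delta,Y]u-\int_{\partial\Omega}\partial_\nu u\,\partial_\nu u_1 .$$
Let $\mathcal H$ be the harmonic function with boundary values $-\partial_\nu u\geq0$. Then
$$\int_\Omega F\mathcal H=\int_{\partial\Omega}\partial_\nu u\,\partial_\nu u_1\le CE. \tag{6.1}$$

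We claim that $\mathcal H\ge cu/d$. Fix $x\in\Omega$ and let $\mathcal B=B_{d(x)/4}(x)$. By Theorem 1, $u(x)$ is at most $C$ times the mean of $u$ on $\mathcal B$. Since $u$ is nonnegative and superharmonic, this mean is at most $2^n\inf_{\mathcal B}u$.

Let $\mathcal G$ and $\mathcal P$ be the Green function and the Poisson kernel of $-\Delta$ in $\Omega$. They satisfy the standard bounds
$$\mathcal G(x,\cdot)\le Cd(x)^{2-n}\ \text{ on }\partial\mathcal B,\qquad \mathcal P(x,z)\ge c\,d(x)|x-z|^{-n}.$$
The maximum principle gives $u\ge c\,u(x)d(x)^{n-2}\mathcal G(x,\cdot)$ outside $\mathcal B$. Taking normal derivatives on $\partial\Omega$, we obtain
$$\mathcal H(x)\ge c\,u(x)d(x)^{n-2}\int_{\partial\Omega}\mathcal P(x,z)^2dz\ge c\,\frac{u(x)}{d(x)} .$$
This proves the claim.

By (6.1), $\int uF/d\le CE$. So $\int_{\{d<d_0\}}uF\le E/2$ for some $d_0=d_0(\Omega)>0$. On $\{d\ge d_0\}$, both $\sup u$ and $\int F$ are at most $C\|u\|_{L^1}$. Therefore
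$$\|u\|_{H^2(\Omega)}\le C\|u\|_{L^1(\Omega)}. \tag{6.2}$$

### Step 2: decay at the boundary

We prove that
$$\int_{\Omega\cap B_\rho(x_0)}u^2\le C\rho^{n+2\alpha}\|u\|_{H^2(\Omega)}^2\qquad\text{for }x_0\in\partial\Omega,\ \rho>0 . \tag{6.3}$$
The argument is local. If $n\le4$, we replace $\Omega$ by $\Omega\times\mathbb R^{5-n}$. Stability is preserved, because $\int\Delta_x\phi\,\Delta_{x'}\phi=\int|\nabla_x\nabla_{x'}\phi|^2\ge0$. So assume $5\le n\le12$, and keep $\alpha,b,B,\eta$ from Section 4.

Move $x_0$ to $0$ and flatten the boundary by a map with unit Jacobian whose differential at $0$ is the identity. On a half-ball $B_{r_0}^+$, the operator $-\Delta$ becomes $L=-\operatorname{div}(\mathsf a\nabla)$, with $\mathsf a$ smooth and symmetric and $\mathsf a(0)=\mathrm{Id}$. Put $\mathcal E(u,h)=\int_{\mathbb R^n_+}Lu\,Lh$.

*A local form of the stability inequality.* Let $Y$ be a smooth vector field supported in $B_{r_0}$ and tangent to $\{x_n=0\}$. Let $h$ be smooth, supported in $B_{r_0}$, and zero on $\{x_n=0\}$. Since $YF=V\,Yu$ and $Vh^2\ge0$, stability gives
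$$Q_{L,Y}(u,h):=\int(YL^2u)(Yu+2h)-\mathcal E(Yu+h,Yu+h)\le0 . \tag{6.4}$$

We rewrite $Q_{L,Y}$ using only second derivatives. For a form $\mathcal S(u,h)=\sum_{|\mu|,|\mu'|\le2}\int c_{\mu\mu'}D^\mu u\,D^{\mu'}h$, put
$$\delta_Y\mathcal S(u,h)=\mathcal S(Yu,h)+\mathcal S(u,Yh).$$
Since $Y$ is tangential, this equals
$$\sum\int c_{\mu\mu'}\big([D^\mu,Y]u\,D^{\mu'}h+D^\mu u\,[D^{\mu'},Y]h\big)-\operatorname{div}(c_{\mu\mu'}Y)\,D^\mu u\,D^{\mu'}h,$$
which is again a form of the same type.

Let $\vartheta=\operatorname{div}Y$. Since $Lu=0$ on the boundary, we have $\int(YL^2u)\psi=-\mathcal E(u,Y\psi+\vartheta\psi)$ whenever $\psi$ vanishes there. Hence
$$Q_{L,Y}(u,h)=-\tfrac12\delta_Y\delta_Y\mathcal E(u,u)-\tfrac12\delta_{\vartheta Y}\mathcal E(u,u)-2\delta_Y\mathcal E(u,h)-2\mathcal E(u,\vartheta h)-\mathcal E(h,h). \tag{6.5}$$
We use (6.5) to define $Q_{L,Y}$ for less regular data.

Introduce the norm
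$$\|h\|_*^2=\sum_{j\le2}\int_{\mathbb R^n_+}r^{2j-4}|D^jh|^2 .$$
If $h$ vanishes on $\{x_n=0\}$, this is equivalent to the $\dot H^2$ norm of its odd extension, by (2.3). Let $\mathcal N$ denote $\|r^{-b}u\|_*$ with the integrals restricted to $B_{r_0}^+$. It is finite, since $u\in C^2$, $u(0)=0$ and $\alpha<1$.

*The flat model.* Let $Y_0=r^{-b}X$ and $Q_0=Q_{-\Delta,Y_0}$. By (6.5) and homogeneity, $Q_0(U,h)$ is continuous for the norm $\|r^{-b}U\|_*+\|h\|_*$.

Let $U\in C_c^\infty(\mathbb R^n\setminus\{0\})$ be odd in $x_n$. Put
$$v=K(r^{-\alpha}U),\qquad \phi=Y_0U,\qquad g=Y_0\Delta^2U,\qquad h=\tfrac12(I*g-\phi).$$
Then $h$ is odd, and $K(r^ah)=\frac12(B-\alpha)v$. The expression for $Q_0$ in (6.4), together with (4.1), gives
$$2Q_0(U,h)=[g]_{-2}^2-\tfrac14[\phi+I*g]_2^2\ge\tfrac12\big([g]_{-2}^2-[\phi]_2^2\big)\ge\tfrac\delta2\|v\|^2 .$$
By density, the conclusion extends to the odd extension of $\eta u$. So there is $h$, vanishing on $\{x_n=0\}$, such that
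$$\|h\|_*\le C\mathcal N,\qquad Q_0(\eta u,h)\ge c\,\|r^{-b}\eta u\|_*^2 . \tag{6.6}$$

*Comparison with the model.* Let $\tilde\eta(t)=\eta_0(2\varepsilon t)$, which equals $1$ on the support of $\eta$. For small $\varepsilon$,
$$Q_{L,\eta Y_0}(u,\tilde\eta h)\le0 .$$
To see this, cut $\eta Y_0$ off in a small ball around $0$ and apply (6.4), extended by density in $h$. Then shrink the ball. The integrals in (6.5) converge by dominated convergence, since $\mathcal N$ and $\|h\|_*$ are finite.

On the support of $\tilde\eta$ we have $r\le e^{-1/(2\varepsilon)}$. There,
$$r^j|D^j(\mathsf a-\mathrm{Id})|\le C_j\varepsilon\quad(j\ge0),\qquad r^j\big(|D^j\eta|+|D^j\tilde\eta|\big)\le C_j\varepsilon\quad(j\ge1).$$
Each of the first four terms of (6.5) has the same degree in $Y$ as in $u$. So moving $\eta$ from $Y$ to $u$ changes only terms that contain a derivative of $\eta$. Replacing $L$ by $-\Delta$ changes only terms that contain $\mathsf a-\mathrm{Id}$ or its derivatives. For the last term,
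$$\mathcal E(\tilde\eta h,\tilde\eta h)\le\int_{\mathbb R^n_+}(\Delta h)^2+C\varepsilon\|h\|_*^2.$$
Hence
$$0\ge Q_{L,\eta Y_0}(u,\tilde\eta h)\ge Q_0(\eta u,h)-C\varepsilon\big(\mathcal N^2+\|h\|_*^2\big).$$

By (6.6), $\|r^{-b}\eta u\|_*^2\le C\varepsilon\mathcal N^2$. Also $\mathcal N\le\|r^{-b}\eta u\|_*+C_\varepsilon\|u\|_{H^2}$. Fixing $\varepsilon$ small gives $\mathcal N\le C\|u\|_{H^2}$. The term $j=0$ in $\mathcal N^2$ is $\int r^{-n-2\alpha}u^2$, so (6.3) follows.

### Step 3: conclusion

By (6.2) and (6.3), the mean of $u$ on $B_{d(x)}(x)$ is at most $Cd(x)^\alpha\|u\|_{L^1}$. Theorem 1, rescaled to this ball, gives
$$u(x)\le Cd(x)^\alpha\|u\|_{L^1},\qquad [u]_{C^\alpha(B_{d(x)/2}(x))}\le C\|u\|_{L^1}.$$
Together these imply the global Hölder estimate.

Now let $f$ satisfy (1.2), and let $(\mu_1,\varphi_1)$ be the first Dirichlet eigenpair of $-\Delta$, with $\varphi_1>0$. Then $\lambda\int f(u_\lambda)\varphi_1=\mu_1^2\int u_\lambda\varphi_1$. By superlinearity, both sides stay bounded as $\lambda\uparrow\lambda^*$.

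Let $\psi$ solve $\Delta^2\psi=1$ with Navier conditions. By Hopf's lemma, $0\le\psi\le C\varphi_1$. So $\int u_\lambda=\lambda\int f(u_\lambda)\psi$ stays bounded. The estimate just proved gives $u^*\in L^\infty(\Omega)$, and $u^*$ is smooth by elliptic regularity. ∎

## 7. Proof of Theorem 3

Note that $p>p_S$ is equivalent to $\beta<a$, and that (1.3) reads $p\,\Theta_0(a-\beta)>\Theta_0(0)$. In every case of the theorem, including $p=p_S$, we can therefore choose $b$ and $p'$ with
$$0\le b<a,\qquad b>a-\beta,\qquad 1<p'<p,\qquad p'\,\Theta_0(b)>\Theta_0(0).$$

**Step 1: a contraction.** Fix $p''\in(p',p)$. The inequality $p''\int|u|^{p-1}\phi^2\le[\phi]_s^2$ holds for all test functions supported outside some ball. This is clear if $u$ is stable outside a compact set. If it failed, there would be violating functions $\phi_k$ with $[\phi_k]_s=1$ and disjoint supports escaping to infinity. They tend weakly to $0$ in $\dot H^s$. So a subsequence is almost orthogonal, and the Morse index would be infinite.

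By Lemma 7, $[(1-\eta)\phi]_s\le(1+C\varepsilon)[\phi]_s$. This uses only the bound on $K\eta K^{-1}-\eta$, which does not require (G). The same inequality holds for dilates of $\eta$. Hence, for $R_0$ large and $V=|u|^{p-1}1_{\{r>R_0\}}$,
$$p'\int V\phi^2\le[\phi]_s^2\qquad\text{for all }\phi\in\dot H^s. \tag{7.1}$$
So the positivity-preserving operator $\mathcal TW=V^{1/2}\,I*(V^{1/2}W)$ has norm at most $1/p'$ on $L^2(\mathbb R^n)$.

We claim that $\mathcal T$ is also a strict contraction on $L^2(r^{-2b}dx)$. Let $W$ be bounded with compact support. Put $g=r^{-b}V^{1/2}W$ and $\phi=r^{-b}I*(r^bg)$. Then $r^a\phi\in L^2(\mathcal C)$, and (2.2) gives
$$K^{-1}(r^{a+2s}g)=Z_bK(r^a\phi).$$
By (2.5), $|Z_b|\ge\Theta_0(b)/\Theta_0(0)$. Using (7.1) and its dual form,
$$\|r^{-b}\mathcal TW\|_{L^2}\le\frac{[\phi]_s}{\sqrt{p'}}\le\frac{\Theta_0(0)}{\sqrt{p'}\,\Theta_0(b)}[g]_{-s}\le\frac{\Theta_0(0)}{p'\,\Theta_0(b)}\|r^{-b}W\|_{L^2}.$$
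This proves the claim.

**Step 2: growth.** From now on let $W=V^{1/2}|u|$ and $\mathcal M(R)=\|u(R\,\cdot)\|_{L^1_s}$. For $R\ge2R_0$, let $\mathcal A_0=\{R<r<2R\}$. Let $\mathcal A_k$ be the $\rho_k$-neighbourhood of $\mathcal A_{k-1}$, where $\rho_k=R/(4k^2)$. All these sets lie in $\{R/2<r<3R\}$. There we have $|\kappa_{\rho_k}*u|\le Ck^{2n}\mathcal M(R)$, and (7.1) gives $\int_{B_{3R}}V\le CR^{2a}$. So (2.1) implies
$$\|W\|_{L^2(\mathcal A_{k-1})}\le\frac1{p'}\|W\|_{L^2(\mathcal A_k)}+Ck^{2n}R^a\mathcal M(R).$$
Iterating in $k$, we obtain
$$\int_{\{R<r<2R\}}|u|^{p+1}\le CR^{2a}\mathcal M(R)^2. \tag{7.2}$$

Suppose that $\mathcal M(R)=O(R^{-\sigma})$ as $R\to\infty$. This holds for $\sigma=-2s$, since $u\in L^1_s$. By (7.2), the mean of $|u|$ on $\mathcal A_0$ is $O(R^{-(2s+2\sigma)/(p+1)})$. Summing over dyadic annuli gives $\mathcal M(R)=O(R^{-\sigma'})$ whenever $0\le\sigma'\le\frac{2s+2\sigma}{p+1}$ and $\sigma'<n$.

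The map $\sigma\mapsto\frac{2s+2\sigma}{p+1}$ is a contraction with fixed point $\beta$. So $\mathcal M(R)=O(R^{-\sigma})$ for every $\sigma<\min\{\beta,n\}$. By (7.2) and the choice of $b$, we get $r^{-b}W\in L^2$.

**Step 3: finite energy.** Since $\mathcal M(R)\to0$, letting $\rho\to\infty$ in (2.1) gives $|u|\le I*|u|^p$. Hence
$$W\le\mathcal TW+W_0,\qquad W_0=V^{1/2}\,I*\big(|u|^p1_{B_{R_0}}\big)\in L^2 .$$
Iterating gives $W\le\mathcal T^kW+\sum_{j<k}\mathcal T^jW_0$. The first term tends to $0$ in $L^2(r^{-2b}dx)$, and the series converges in $L^2$. Thus $W\in L^2$.

It follows that $u\in L^{p+1}$, and that $|u|^p\in\dot H^{-s}$ by the dual form of (7.1). With $F=|u|^{p-1}u$, formula (2.1) now gives $u=I*F\in\dot H^s$. This proves the statement for $p=p_S$.

**Step 4: the Pohozaev identity.** Let $Y(x)=\zeta(x/R)\,x$. Computing $\int F\,Y\cdot\nabla u$ in two ways, we get
$$-\frac1{p+1}\int(\operatorname{div}Y)|u|^{p+1}=\frac12\iint\big(Y(x)-Y(y)\big)\cdot\nabla I(x-y)\,F(x)F(y)\,dx\,dy .$$
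The integrand on the right is bounded by $C\,I(x-y)|F(x)||F(y)|$, which is integrable by Step 3. Let $R\to\infty$ and use $XI=-2aI$. We obtain
$$\Big(\frac n{p+1}-a\Big)\int|u|^{p+1}=0 .$$
If $p\ne p_S$, the factor in parentheses is nonzero, so $u\equiv0$. ∎
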